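# The rational homotopy of equivariant BTOP for every finite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$ we compute the rational homotopy groups of the classifying space $BTOP_G$ of stable topological $G$-bundles. The answer is given by the 2-modular Brauer characters of the Weyl groups of the subgroups of $G$. We also determine the map from $BO_G$ on rational homotopy, and hence the rational homotopy of the stable smoothing space $TOP_G/O_G$. This shows exactly how much of Novikov's theorem holds equivariantly.

## 1. Introduction

Let $G$ be a finite group. For an orthogonal representation $V$, let $TOP_G(V)$ be the group of $G$-homeomorphisms of $V$ fixing $0$, and let $O_G(V)$ be its orthogonal subgroup. Let $TOP_G$ and $O_G$ be the colimits over all representations. The map $BO_G\to BTOP_G$ decides which equivariant characteristic classes are stable topological invariants. Its fibre $TOP_G/O_G$ governs stable $G$-smoothings [L].

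### Previous results

- For $G=1$ the map is a rational equivalence [KS]. This contains Novikov's theorem on Pontryagin classes.
- For $G$ of odd order, Madsen and Rothenberg proved stable equivariant transversality and described the stable automorphism groups by $L$-theory [MR1, MR2]. For odd order groups, the ranks in Theorem A should be credited to them. They also showed that transversality fails for $C_2$.
- Wang [W1], using work of Ewing [E], computed $\pi_*(TOP_G/O_G)\otimes\mathbb Q$ for $G$ of prime order. He also proved that rational Chern classes are invariants of $C_4$-microbundles, if one stabilizes only by trivial and free representations.
- For all finite groups, Cappell and Shaneson [CS] solved the analogous problem in degree zero, the rational topological classification of representations. See also [HP].
- The Atiyah–Singer signature classes are topologically invariant [MR1, CSW, RW]. Under suitable hypotheses they determine a compact $G$-manifold up to finite ambiguity within its isovariant homotopy type [RW].

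I know of no computation of $\pi_*BTOP_G\otimes\mathbb Q$ for a group of even order other than $C_2$.

### Results

For a finite group $W$ with complex representation ring $R(W)$, put
$$R_m(W)=\{\chi\in R(W)\otimes\mathbb Q:\ \bar\chi=(-1)^m\chi\}.$$
These are the class functions $\chi:W\to\mathbb Q(\zeta_{|W|})$ such that $\chi(w^{-1})=(-1)^m\chi(w)$ and $\chi(w^b)=\gamma_b\chi(w)$ for every Galois automorphism $\gamma_b:\zeta\mapsto\zeta^b$.

Let $\mathrm{Br}_m(W)$ be the space of their restrictions to the elements of **odd order**. It is the $(-1)^m$-eigenspace of duality on rationalized 2-modular Brauer characters. If $W$ has $u$ real conjugacy classes and $v$ inverse pairs of non-real classes of odd order, its dimension is $u+v$ for $m$ even and $v$ for $m$ odd. Write $WH=N_GH/H$.

**Theorem A.** *For every finite group $G$, the group $\pi_kBTOP_G$ is torsion when $k$ is odd. For $m\ge1$, the signature invariants of §2 give an isomorphism*
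$$\sigma:\ \pi_{2m}BTOP_G\otimes\mathbb Q\ \xrightarrow{\ \cong\ }\ \bigoplus_{(H)}\mathrm{Br}_m(WH),$$
*where $(H)$ runs over the conjugacy classes of subgroups of $G$.*

The space $BO_G$ is a product of copies of $BO$, $BU$ and $BSp$. Its odd homotopy groups are finite, and $\pi_{2m}BO_G\otimes\mathbb Q\cong R_m(G)$ by the equivariant Chern character
$$E\longmapsto\chi_E=\sum_{\psi\ \mathrm{irreducible}}\big\langle \mathrm{ch}_m\mathrm{Hom}_G(\psi,E\otimes\mathbb C),[S^{2m}]\big\rangle\,\psi .$$
Let $q$ be the odd part of $|G|$. Put $\Gamma=(\mathbb Z/|G|)^\times$ and $I=\ker(\Gamma\to(\mathbb Z/q)^\times)$. Let $\chi^I$ be the average of $\gamma_b\chi$ over $b\in I$. Let $\mathrm{Fr}=\gamma_b$ for some $b\in\Gamma$ with $b\equiv2 \pmod q$. Thus $I$ is the inertia group at 2 and $\mathrm{Fr}$ is a Frobenius element.

**Theorem B.** *The kernel $K_m$ of $R_m(G)=\pi_{2m}BO_G\otimes\mathbb Q\to\pi_{2m}BTOP_G\otimes\mathbb Q$ is*
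$$K_m=\{\chi:\chi^I=0\}\quad(m\ge2),\qquad K_1=\{\chi:\mathrm{Fr}\,\chi^I=\chi^I\}.$$
*Consequently $\pi_{2m}(TOP_G/O_G)\otimes\mathbb Q\cong K_m$, and*
$$\operatorname{rank}\pi_{2m-1}(TOP_G/O_G)=\sum_{(H)}\dim \mathrm{Br}_m(WH)-\dim R_m(G)+\dim K_m .$$

For groups of prime order this recovers Wang's computation. Here are some other ranks, for $i,k\ge1$.

| $G$ | $\pi_{4i}BTOP_G$ | $\pi_{4i-2}BTOP_G$ | $\pi_k(TOP_G/O_G)$ for $k\equiv0,1,2,3 \pmod 4$ |
|---|---|---|---|
| $C_4$ | 3 | 0 | 0, 0, 1, 0 |
| $C_8$ | 4 | 0 | 1, 0, 3, 0 |
| $C_2\times C_2$ | 5 | 0 | 0, 0, 0, 1 |
| $S_3$ | 5 | 0 | 0, 0, 0, 2 |
| $A_5$ | 13 | 1 | 0, 1, 0, 8 |

**Corollary C.**

1. *If $G$ is a 2-group, taking fixed subbundles gives a map $BTOP_G\to\prod_{(H)}BTOP$ that is an isomorphism on rational homotopy groups.*
2. *The map $BO_G\to BTOP_G$ is injective on rational homotopy in all degrees above 2 if and only if all characters of $G$ take values in $\mathbb Q(\zeta_q)$.*
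3. *It is an isomorphism on all rational homotopy groups if and only if $|G|\le2$.*
4. *If $K_m\neq0$, then for some $V$ infinitely many pairwise non-$G$-diffeomorphic smooth $G$-manifolds are $G$-homeomorphic to $S^{2m}\times S^V$.*

For example, let $C_4$ act by $i$ on a complex bundle over $S^{2m}$ with $m$ odd. Some multiple of this bundle becomes topologically trivial after adding a representation. So Wang's theorem on Chern classes fails once the sign representation is allowed.

There is also a global consequence, which we do not use below. With the equivariant infinite loop structure on $TOP/O$ described in [W1, Proposition 2.1], the splitting of rational $G$-spectra gives
$$[X,TOP/O]^G\otimes\mathbb Q\cong\prod_kH^k_G(X;\underline\pi_k\otimes\mathbb Q)$$
for every finite $G$-complex $X$. Theorems A and B for the subgroups of $G$ supply the coefficients in all positive degrees.

### Method

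In §2 we construct a topologically invariant $g$-signature of a family of homeomorphisms, without transversality. Stabilizing by a complex line on which $g$ acts by $\lambda\neq1$ multiplies it by $(\lambda+1)/(\lambda-1)$. Hence only elements of odd order survive stabilization. The sign representation plays a similar role in [CS, HP].

In §§3–4 we show that these signatures are complete rational invariants for one stratum at a time. Section 5 assembles the strata, and §6 evaluates the invariants on vector bundles.

Apart from classical manifold topology, the inputs are Weinberger's stratified surgery sequence and Quinn's stratified $s$-cobordism theorem. They are stated in §4.2.

## 2. Signatures without transversality

We need topological Atiyah–Singer numbers together with their product formula, and we construct them directly. The construction adapts Novikov's codimension one signature [N] and Gromov's proof of Novikov's theorem [G].

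### 2.1. Cycles

Let $C$ be a finite group. In this section manifolds are topological and oriented, actions preserve orientation, and cohomology has real coefficients. We write $\operatorname{sign}$ for the equivariant signature of a closed manifold [AS].

A *cycle of degree $2l$* over an oriented representation $U$ is a $C$-manifold $M$ without boundary, of dimension $\dim U+2l$, with a proper equivariant map $M\to U$. Bordisms are also required to be proper over $U$.

Let $Z$ be a closed smooth $C$-manifold of even dimension, and let $\phi:Z\times\mathbb R^r\to U$ be an equivariant submersion. Locally $\phi$ is a projection. So $M\times_U(Z\times\mathbb R^r)$ is a manifold, and it is a cycle over $\mathbb R^r$. Its bordism class depends only on that of $M$. Its bordism class is also unchanged by a homotopy between two submersions, provided the homotopy is itself a submersion.

**Proposition 2.1.** *Cycles $N$ of degree $2l$ over the trivial representations $\mathbb R^r$ have an invariant $\operatorname{Sig}N\in R_l(C)$, equal to $\operatorname{sign}N$ when $r=0$, such that:*

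1. *$\operatorname{Sig}$ is an additive bordism invariant;*
2. *$\operatorname{Sig}(N\times\mathbb R\to\mathbb R^{r+1})=\operatorname{Sig}N$;*
3. *$\operatorname{Sig}(N\times Z)=\operatorname{Sig}N\cdot\operatorname{sign}Z$ for closed $Z$ of even dimension.*

*Proof.* **The case $r=1$.** Write $N_{s,t}$ for the preimage of $(s,t)$. Let $\iota\in H^1_c(N_{0,1})$ be the pullback of the generator of $H^1_c(0,1)$. It may be supported over any subinterval. The form
$$(x,y)\longmapsto\langle x\,y\,\iota,[N_{0,1}]\rangle$$
on $H^l(N_{0,1})$ has finite rank, because the homology class $\iota\cap[N_{0,1}]$ is carried by a finite complex. Define $\operatorname{Sig}N$ to be its equivariant signature modulo the radical. The Künneth theorem gives (3), and it gives (2) for $r=0$.

For (1), suppose $N=\partial B$. Let $\Lambda\subset H^l(N_{0,1})$ consist of the classes whose restriction to $N_{t,1}$ extends over $B_{t,1}$ for some $t<1$. This subspace is invariant and isotropic. It suffices to show that every $y\perp\Lambda$ lies in $\Lambda$ modulo the radical.

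For $Y=N$ or $B$, put
$$H^*_+(Y)=\operatorname*{colim}_{s\to0}H^*(Y_{0,1},Y_{0,s}),\qquad H^*_\infty(Y)=\operatorname*{colim}_{t\to1}H^*(Y_{t,1}).$$
The triples $(Y_{0,1},\,Y_{0,s}\sqcup Y_{t,1},\,Y_{0,s})$ give an exact sequence
$$H^l_+(Y)\to H^l_\infty(Y)\xrightarrow{\delta}H^{l+1}_c(Y_{0,1})\to H^{l+1}_+(Y).$$
For $y\in H^l(Y_{0,1})$ we have $\delta y=\pm y\iota$. The image of $H^l_+(N)$ in $H^l(N_{0,1})$ lies in the radical.

We claim that $H_c^{l+1}(B_{t,1})\to H^{l+1}(B_{0,1},B_{0,1/2})$ is zero for $t$ close to 1. For $t>1/2$ this map factors through $H_c^{l+1}(B_{1/2,2})$. It has finite rank, since $B_{t,1}$ is relatively compact in the manifold $B_{1/2,2}$. The images decrease as $t$ increases. A class in their intersection vanishes on every pair $(B_{0,t},B_{0,1/2})$, so it is zero. This proves the claim. Fix such a $t$.

Let $y\perp\Lambda$. The Poincaré dual of $\delta y$ annihilates the kernel of $H^l(N_{0,1})\to H^{l+1}(B_{t,1},N_{t,1})$. So it comes from
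$$H_{l+1}(B_{t,1},N_{t,1})\cong H_c^{l+1}(B_{t,1}).$$
Thus $\delta y=w|_N$ for some $w\in H_c^{l+1}(B_{t,1})$. By the claim, $w=\delta u$ in $H_c^{l+1}(B_{0,1})$ for some $u\in H^l_\infty(B)$. Then $y-u|_N\in H^l_\infty(N)$ comes from some $z\in H^l_+(N)$. Hence $y-z\in\Lambda$, as required.

**The case $r\ge2$.** The manifold $Z_0=\#^2(\mathbb{CP}^2\,\#\,(S^1\times S^3))$ has Euler characteristic 0 and signature 2. So the open manifold $Z_0\times\mathbb R$ has two independent vector fields. By Phillips's theorem [P] it admits a submersion $\psi=(\psi_1,\psi_2)$ to $\mathbb R^2$. Restricting to a bounded interval and reparametrizing, we may assume that $\psi$ is bounded.

Pull $N$ back along $\psi$, using the last two coordinates of $\mathbb R^r$. This gives a cycle $N'$ over $\mathbb R^{r-1}$. Define $\operatorname{Sig}N=\frac12\operatorname{Sig}N'$. Properties (1) and (3) follow by induction.

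For (2) with $r\ge1$, note that $(N\times\mathbb R)'$ is the pullback of $N$ along $\psi_1$ in the last coordinate. Choose $K>\sup\psi_1$. The linear homotopies from $\psi_1(z,t)$ to $K+e^t$, and from $K+e^t$ to $t$, are submersions. Hence $(N\times\mathbb R)'$ is bordant to $N\times Z_0$, and (3) applies. ∎

By (1) and (2), $\operatorname{Sig}$ is invariant under linear changes of coordinates, with orientations transported. A smooth cycle is bordant to the product of a regular fibre with $\mathbb R^r$, as one sees by shrinking $\mathbb R^r$ into a small ball. So in the smooth case $\operatorname{Sig}$ is the signature of a regular fibre.

### 2.2. Nontrivial representations

Let $C=\langle g\rangle$, and choose a decomposition $U=U^g\oplus\bigoplus_i\mathbb C_{\lambda_i}$, where $g$ acts on $\mathbb C_\lambda$ by $\lambda\ne1$.

For $\lambda$ of order $d$, let $Z_\lambda$ be the Fermat curve $x^d+y^d+z^d=0$, with $g$ multiplying $x$ by $\lambda$. It has $d$ fixed points, each with tangent space $\mathbb C_\lambda$. Elsewhere the action of $\mathbb Z/d$ is free. The $G$-signature theorem gives
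$$\operatorname{sign}(g,Z_\lambda)=d\,\frac{\lambda+1}{\lambda-1}.$$

Choose a smooth equivariant map $\phi_0:Z_\lambda\to\mathbb C_\lambda$ that is a holomorphic local coordinate on a neighbourhood $O$ of the fixed points. Choose smooth equivariant maps $\phi_1,\dots,\phi_r$ that vanish near the fixed points and whose values span $\mathbb C_\lambda$ over $\mathbb R$ at each point outside $O$. Then $\phi_0+\sum t_i\phi_i$ is a submersion for small $t$. After reparametrizing, it is a submersion $Z_\lambda\times\mathbb R^r\to\mathbb C_\lambda$.

The product of these maps with the identity of $U^g$ is a submersion $\phi:Z\times\mathbb R^r\to U$, for a new $r$, where $Z=\prod Z_{\lambda_i}$. For a cycle $f:M\to U$, define
$$s_g(M)=\frac1{|Z^g|}\operatorname{Sig}\big(M\times_U(Z\times\mathbb R^r)\big)(g).$$

**Lemma 2.2.**

(a) *$s_g$ is an additive bordism invariant.*

(b) *Multiplying $M$ and $U$ by $\mathbb R$ leaves $s_g$ unchanged. Multiplying them by $\mathbb C_\lambda$ multiplies it by $(\lambda+1)/(\lambda-1)$.*

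(c) *If the cycle is smooth and $F$ is a regular fibre of $M^g\to U^g$, then*
$$s_g(M)=\Big\langle\prod x\coth x\ \prod\frac{\lambda e^{2y}+1}{\lambda e^{2y}-1},\ [F]\Big\rangle .$$
*As in the $G$-signature theorem, the $x$ are the formal roots of $TF$, and the $y$ are those of the normal eigenbundles of $M^g$ in $M$.*

(d) *If $U^g=0$ and $M$ is closed, then $s_g(M)=\operatorname{sign}(g,M)$.*

(e) *If $g$ has odd order, the number*
$$\sigma_g(M)=s_g(M)\prod_i\frac{\lambda_i-1}{\lambda_i+1}$$
*is independent of all choices and unchanged by stabilization. On cycles of degree $2m$ it satisfies $\sigma_{g^b}=\gamma_b\sigma_g$ for $b$ prime to $|C|$, and $\sigma_{g^{-1}}=(-1)^m\sigma_g$.*

*Proof.* Parts (a) and (b) follow from Proposition 2.1.

Near its fixed set, the fibre product is a union of $|Z^g|$ copies of a neighbourhood of $M^g$ in $M$, times a Euclidean space. Applying the $G$-signature theorem to a regular fibre gives (c). In (d) we may take $f=0$. Proposition 2.1(3) then reduces it to the case of a point, which follows from (c).

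For (e), write $\operatorname{Sig}_\phi$ for the invariant of the pullback along $\phi$. Then $\sigma_g=\operatorname{Sig}_\phi(g)/\operatorname{sign}(g,Z)$. Given another submersion $\phi':Z'\times\mathbb R^{r'}\to U$, all the maps $(1-\tau)\phi+\tau\phi'$ on the product of the two domains are submersions. Hence
$$\operatorname{Sig}_\phi\cdot\operatorname{sign}Z'=\operatorname{Sig}_{\phi'}\cdot\operatorname{sign}Z .$$
This proves independence. So one $\phi$ serves for all generators of $C$, and the two symmetries follow from those of characters. ∎

### 2.3. Invariants of homeomorphisms

Let $j=2m-1$, and let $h$ be an orientation-preserving $C$-homeomorphism of $S^j\times U$. Suppose that $\mathrm{pr}_U\circ h$ is properly $C$-homotopic to $\mathrm{pr}_U$. A choice of homotopy makes the mapping torus $M_h$ a cycle of degree $2m$ over $U$. Put $s_g(h)=s_g(M_h)$.

A bundle over a pair of pants shows that $s_g$ is additive under composition, with the homotopies concatenated. For $h=\mathrm{id}$ and any homotopy, Lemma 2.2(c) gives zero, because $\dim F>0$ and the characteristic classes are trivial. Hence $s_g(h)$ does not depend on the homotopy, and it is a homomorphism in $h$. It is a concordance invariant by (a).

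If only a power $h^e$ satisfies the homotopy condition, call $h$ *admissible* and put $s_g(h)=s_g(h^e)/e$. Define $\sigma_g(h)$ in the same way.

A based family $S^j\to TOP_C(U)$ is a homeomorphism of $S^j\times U$. It becomes admissible after stabilization. Indeed, $\pi_j$ of the space of proper equivariant self-maps of $U$ stabilizes to the equivariant stable stem $\pi_j^C(S^0)$, which is finite by the tom Dieck splitting.

Now let $\alpha\in\pi_{2m-1}TOP_G(V)$, let $H\le G$, and let $w\in WH$ have odd order. Define
$$\sigma(\alpha)(H,w)=\sigma_w(\alpha|_{V^H}).$$
By Lemma 2.2(e), this defines the homomorphism in Theorem A.

To evaluate it on a vector bundle $E$ over $S^{2m}$, put
$$c_m(\lambda)=\frac{d^m}{dx^m}\Big|_{0}\log\frac{\lambda e^{2x}+1}{\lambda e^{2x}-1}\quad(\lambda\ne\pm1),\qquad c_m(1)=\frac{d^m}{dx^m}\Big|_0\log(x\coth x).$$
The mapping torus is the pullback of $E^H$ along a degree one map $S^1\times S^j\to S^{2m}$. The fibre $F$ maps to $S^{2m}$ with degree one. Products vanish in $\tilde H^*(S^{2m})$, so Lemma 2.2(c) gives
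$$\sigma(E)(H,w)=\tfrac12\sum_\lambda c_m(\lambda)\,n_\lambda(w,\chi_E^H).\tag{1}$$
Here $n_\lambda(w,\chi^H)$ is the multiplicity of the eigenvalue $\lambda$ of $w$ on the $H$-fixed part of $\chi$, extended linearly in $\chi$.

## 3. Isovariant self-maps of spheres

The next lemma is a rational statement in the spirit of the Browder–Straus theorem (see [S]).

Let a finite group $W$ act simplicially on a PL $n$-sphere $S$, preserving orientation. Suppose the action is free outside an invariant subcomplex $A$ with $\dim A\le n-c$, where $c\ge3$ and $\dim\emptyset=-1$. Let $\mathcal G(S,A)$ be the monoid of $W$-maps $S\to S$ that are the identity on $A$ and send $S\setminus A$ into itself.

**Lemma 3.1.** *Let $0\le i\le 2c-n-4$. Let $f:(D^i,\partial D^i)\to(\mathcal G(S,A),\mathrm{id})$ be a family of degree one maps. Then some pointwise power of $f$ is homotopic rel $\partial D^i$ to the constant family $\mathrm{id}$.*

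*Proof.* We induct on $n$, and freely replace $f$ by powers and by homotopic families. Subdivide so that the stabilizer of each simplex fixes it pointwise.

**Step 1: making $f$ the identity near $A$.** Treat the orbits of simplices of $A$ in order of increasing dimension. Let $\tau$ be the next simplex, of dimension $e$, so that $f$ is already the identity near $\partial\tau$. Let $(L,A')$ be its link in $(S,A)$.

The open star of $\tau$ is the product of $\operatorname{int}\tau$ with the open cone on $L$. Use coordinates $(x,r,l)$ on it. Choose a closed disc $D\subset\operatorname{int}\tau$ so large that $f$ is the identity near $\tau\setminus\operatorname{int}D$.

For $x\in D$ and small $r>0$, write $f_u(x,r,l)=(x',r',l')$. Here $r'>0$, because $f_u^{-1}(\tau)=\tau$. Deform $(x',r')$ linearly to $(x,r)$, damping the deformation by a function of $r$. Do the same on the translates of $\tau$. This deformation stays in $\mathcal G(S,A)$ and is stationary wherever $f$ was the identity. For some $\varepsilon>0$ we now have
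$$f_u(x,r,l)=(x,r,\theta_{u,x,r}(l))\qquad(x\in D,\ 0<r\le\varepsilon).$$

For each $r$ this gives a map $\theta_r:(D^i\times D,\partial)\to(\mathcal G(L,A'),\mathrm{id})$, for the group $W_\tau$. Its members have degree one. This follows from connectedness if $i+e>0$. If $i=e=0$, the degree is the local degree of $f$ at the vertex $\tau$, which equals $\deg f$.

The pair $(L,A')$ satisfies the hypotheses with the same $c$, and $i+e\le2c-\dim L-4$. By induction, after taking a power of $f$, the family $\theta_\varepsilon$ is null-homotopic.

Any two paths defined on $(0,\varepsilon]$ with the same endpoint are homotopic rel that endpoint. So we can deform $r\mapsto\theta_r$, keeping $\theta_\varepsilon$ fixed, until it is the identity for small $r$. The deformation is continuous at $r=0$ because it preserves $x$ and $r$. Now $f$ is the identity near $W\tau$ as well.

**Step 2: the exterior.** If $A=\emptyset$ and $i=0$, the result is the equivariant Hopf theorem for free actions. Exclude this case.

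Let $X$ be the exterior of an invariant regular neighbourhood of $A$ on which $f$ is the identity. By general position, $X\simeq S\setminus A$ is $(c-2)$-connected. Therefore $\pi_tX\otimes\mathbb Q=\tilde H_t(X;\mathbb Q)$ for $t\le2c-4$.

Consider the space of equivariant maps $X\to S\setminus A$ rel $\partial X$. By obstruction theory, its $\pi_i$ is finite provided the finitely generated groups $H^p(X/W,\partial X/W;\pi_{p+i}X)$ are finite. Since $p+i\le n+i\le2c-4$, these groups embed rationally in
$$H_{n-p}(X;\mathbb Q)\otimes\tilde H_{p+i}(X;\mathbb Q).$$
For $p=n$ the second factor vanishes. For $p<n$, a nonzero product would force both $n-p\ge c-1$ and $p+i\ge c-1$, which is impossible. So $\pi_i$ is finite. This proves the lemma for $i>0$.

For $i=0$, the class of $f$ lies in a finite monoid, and we must check that it is a unit. As a proper degree one self-map of $S\setminus A$, the map $f$ is surjective on integral homology, and hence bijective on it. The space is simply connected and the action is free, so $f$ is an equivariant homotopy equivalence. It is the identity on the regular neighbourhood, so it is an equivalence relative to that neighbourhood. ∎

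## 4. One stratum

Let $\bar\rho$ be the reduced regular representation of $G$. We use the cofinal sequence
$$V_a=4a(\mathbb R\oplus2\bar\rho),\qquad \dim V_a^K=4a\,(2[G:K]-1).$$
Fix a proper subgroup $H$, and put
$$W=WH,\qquad U=V_a^H,\qquad \Sigma=\bigcup_{K\supsetneq H}V_a^K,\qquad n=\dim U .$$
The group $W$ acts freely on $U\setminus\Sigma$. Each $U^g$ is a complex vector space of real dimension divisible by 4. Moreover
$$\dim U-2\dim\Sigma\ge4a,\tag{2}$$
even when $H$ has index two in a larger subgroup.

Let $\mathcal L_W(U,\Sigma)$ be the group of $W$-homeomorphisms of $U$ that fix $\Sigma$ pointwise. Put $\ell_j(H)=\operatorname{colim}_a\pi_j\mathcal L_W(U,\Sigma)$. This section proves the following.

**Theorem 4.1.** *The group $\ell_j(H)$ is torsion for even $j\ge0$. For $m\geq1$, the invariants $\sigma_w$ give an isomorphism $\ell_{2m-1}(H)\otimes\mathbb Q\cong\mathrm{Br}_m(W)$.*

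Fix $j$, and assume from now on that $4a\ge j+5$.

### 4.1. From block homeomorphisms to families

A *block homeomorphism* of a $W$-pair $(Y,A)$ is a $W$-homeomorphism of $D^j\times Y$ that is the identity on $\partial D^j\times Y\cup D^j\times A$. Concordances are taken relative to the same subset. A based $j$-parameter family of homeomorphisms is an example.

Let $h$ be a block homeomorphism of $(U,\Sigma)$. Extend it by the identity to $\mathbb R^j\times U\subset S^j\times U$. Let $T_x$ be translation by $x\in\mathbb R^j$. As $x\to\infty$, the conjugate $T_{-x}hT_x$ tends to the identity. So these conjugates form a based family
$$\operatorname{sc}(h):S^j\to\mathcal L_W(\mathbb R^j\times U,\ \mathbb R^j\times\Sigma).$$
This construction and the next lemma apply to any representation with an invariant union of subspaces.

**Lemma 4.2.**

(a) *If $h$ is a based family, then $\operatorname{sc}(h)$ is homotopic to its stabilization.*

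(b) *If $h$ is concordant to the identity, then $\operatorname{sc}(h)$ is null-homotopic after stabilizing by $\mathbb R$.*

(c) *If $j$ is odd and $h$ is admissible for $g$, then so is $\operatorname{sc}(h)$, and $s_g(\operatorname{sc}h)=s_g(h)$.*

*Proof.* (a) If $h(x,v)=(x,\alpha_xv)$, then $\operatorname{sc}(h)_x(y,v)=(y,\alpha_{x+y}v)$. Use the homotopy $(y,\alpha_{x+ty}v)$.

(b) Extend the concordance to $\mathbb R\times\mathbb R^j\times U$, by $\mathrm{id}\times h$ on one side and by the identity on the other. Conjugating it by translations of $\mathbb R\times\mathbb R^j$ gives a homotopy parametrized by $[-\infty,\infty]$.

(c) Write $h(z,v)=(z+e(z,v),h_2(z,v))$. For $0\le t\le1$ consider
$$(x,y,v)\longmapsto\big(x+(1-t^2)e(z,v),\ y+t\,e(z,v),\ h_2(z,v)\big),\qquad z=x+ty .$$
In the linear coordinates $(z,\ v,\ tx-(1-t^2)y)$ this map is $h\times\mathrm{id}$, so it is a homeomorphism. It is the identity where $z\notin D^j$, so it extends over $x=\infty$. We obtain an isotopy of $S^j\times\mathbb R^j\times U$ from $h\times\mathrm{id}$ to $\operatorname{sc}(h)$. Now apply Lemma 2.2(b). ∎

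### 4.2. Surgery

We use the following results.

**Stratified surgery** (Weinberger [We]; see also [HW, §5] and [CWY, §§2–3]). Let $X$ be a compact stratified polyhedron with singular set $X_s$. Assume that all strata have dimension at least 5 and that $X\setminus X_s$ is a connected oriented $n$-manifold. For $k\ge1$, let $\mathcal S_k(X)$ be the group of topological stratified simple structures on $D^k\times X$, relative to the boundary and to $D^k\times X_s$. After inverting 2 there is an exact sequence
$$\cdots\to L_{n+k+1}(\mathbb Z\pi)\to\mathcal S_k(X)\xrightarrow{\eta}H_{n+k}(X;\mathbb L)\to L_{n+k}(\mathbb Z\pi).\tag{3}$$
Here $\pi=\pi_1(X\setminus X_s)$, the cosheaf $\mathbb L$ is $O\mapsto\mathbb L^{-\infty}(O\setminus X_s)$, and the last map is assembly. The normal invariant $\eta$ is local: its restriction to an open set $O$ depends only on the part of the structure over $D^k\times O$. Inverting 2 removes the Tate cohomology terms that compare the different decorations.

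**The stratified $s$-cobordism theorem** (Quinn [Q]). In these dimensions, a stratified $h$-cobordism with vanishing torsion is a product, extending given product structures on its sides and on its singular set. Thus an element of $\mathcal S_{j+1}(X)$ is a concordance class of block homeomorphisms of $(X,X_s)$ equipped with a stratified homotopy to the identity.

**The multisignature** (Wall [Wa, §13A]). For a finite group $K$, the odd $L$-groups of $\mathbb ZK$ are torsion, and $L_{2l}(\mathbb ZK)\otimes\mathbb Q\cong R_l(K)$. This isomorphism respects induction and restriction.

Let $(S^U,S^\Sigma)$ be the pair of one-point compactifications. Let $\mathcal B_j$ be its group of concordance classes of block homeomorphisms, which is abelian for $j\ge1$. Put $X=S^U/W$, $X_s=S^\Sigma/W$ and $\mathcal G=\mathcal G(S^U,S^\Sigma)$. Stratified homotopies of the identity of $X$ rel $X_s$ lift uniquely to $S^U$. So there is an exact sequence
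$$\pi_{j+1}\mathcal G\to\mathcal S_{j+1}(X)\to\mathcal B_j\to\pi_j\mathcal G.\tag{4}$$

By (2), Lemma 3.1 applies for $i\le j+1$. So $\pi_{j+1}\mathcal G$ is torsion, and every element of $\mathcal B_j$ has a power that comes from $\mathcal S_{j+1}(X)$. (For $j=0$, square first to get degree one.) For odd $j$ it follows that every element of $\mathcal B_j$ is admissible, and that
$$\mathcal A:=\mathcal B_j\otimes\mathbb Q\cong\mathcal S_{j+1}(X)\otimes\mathbb Q.$$

For a cyclic subgroup $C\le W$, put
$$\Sigma_C=V_a^G\cup\bigcup_{1\ne C'\le C}U^{C'}\subset\Sigma .$$
Everything above also applies to $(C,\Sigma_C)$. We obtain vector spaces $\mathcal A_C$, with restriction maps $\mathcal A\to\mathcal A_C\to\mathcal A_{C'}$ for $C'\le C$.

**Proposition 4.3.** *If $j$ is even, then $\mathcal B_j$ is torsion. If $j=2m-1$, then $\dim\mathcal A=\dim R_m(W)$. In that case, let $\Omega\subset W$ be closed under conjugation and taking powers. Then*
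$$\dim\ker\Big(\mathcal A\to\prod_{g\in\Omega}\mathcal A_{\langle g\rangle}\Big)\le\dim\{\chi\in R_m(W):\chi|_\Omega=0\}.$$
*The same statements hold with $(C,\Sigma_C)$ in place of $(W,\Sigma)$.*

*Proof.* The set $\Sigma$ has codimension at least 3. So $\pi=W$, and the stalk of $\mathbb L$ at the orbit of $x$ is the $L$-spectrum of $\mathbb ZW_x$. The fixed point $\infty$ splits the assembly map in (3). Hence
$$\mathcal S_{j+1}(X)\otimes\mathbb Q\cong H_{n+j+1}(X,\infty;\mathbb L)\otimes\mathbb Q .$$

Consider the Atiyah–Hirzebruch spectral sequence of an invariant pair $(Y,Y')$ in $S^U$, tensored with $\mathbb C$. Its odd rows vanish. The term $E^2_{p,2l}$ is Bredon homology with coefficients $R_l(-)\otimes\mathbb C$. As one checks on orbits, this is the $(-1)^l$-eigenspace of $g\mapsto g^{-1}$ on
$$\Big(\bigoplus_{g\in W}H_p(Y^g,Y'^g;\mathbb C)\Big)_W .$$

For $(S^U,\infty)$, each $g$ contributes one copy of $\mathbb C$, in degree $\dim U^g\equiv0\pmod4$. The group $W$ preserves the complex orientations of the spaces $U^g$. The spectral sequence collapses by parity. It vanishes in odd total degree and has dimension $\dim R_m(W)$ in total degree $n+2m$. With (4), this proves the first two assertions.

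For each $g\in\Omega$, choose $x_g\in U$ whose isotropy group in $G$ is the preimage of $\langle g\rangle$ in $N_GH$. Such a point exists because $V_a$ contains the regular representation. Let $P$ be the union of the $W$-orbits of these points.

The spectral sequence of $(S^U,S^U\setminus P)$ also collapses by parity. The map into it is injective on the summands with $g\in\Omega$, since a fundamental class restricts to a local orientation. Therefore the kernel of
$$H_{n+2m}(X,\infty;\mathbb L)\otimes\mathbb Q\to H_{n+2m}(X,X\setminus (P/W);\mathbb L)\otimes\mathbb Q$$
has at most the asserted dimension.

Near $x_g$ the sets $\Sigma$ and $\Sigma_{\langle g\rangle}$ coincide, and $W_{x_g}=\langle g\rangle$. So a structure for $(W,\Sigma)$ and its restriction to $(\langle g\rangle,\Sigma_{\langle g\rangle})$ are the same over a small neighbourhood of the image of $x_g$. By locality, their normal invariants agree there. An element that restricts to zero for every $g\in\Omega$ therefore lies in the kernel just estimated.

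The proof for $(C,\Sigma_C)$ is identical. ∎

### 4.3. Signatures detect everything

Let $j=2m-1$. For each $g\in W$, make any of the choices allowed in §2.2. The resulting homomorphism $s_g:\mathcal A\to\mathbb C$ factors through $\mathcal A_{\langle g\rangle}$.

**Proposition 4.4.** *The family $(s_g)_{g\in C}$ is injective on $\mathcal A_C$ for every cyclic $C\le W$. The family $(s_g)_{g\in W}$ is injective on $\mathcal A$.*

*Proof.* The second statement follows from the first and from Proposition 4.3 with $\Omega=W$. We prove the first by induction on $|C|$.

For $C=1$, the space $\mathcal A_C$ is zero if $m$ is odd and is one-dimensional if $m$ is even. In the latter case $c_m(1)$ is a nonzero multiple of the $m$-th Bernoulli number. Take a linear family on the orthogonal complement of $V_a^G$ in $U$ with nonzero Pontryagin class. By (1), it has $s_1\ne0$.

Now let $C\neq1$. Let $\mathcal A'\subset\mathcal A_C$ and $R'\subset R_m(C)$ be the subspaces that restrict to zero on all proper subgroups. By induction, the common kernel of the $s_g$ lies in $\mathcal A'$. By Proposition 4.3, $\dim\mathcal A'\le\dim R'$. So it suffices to show that the image of $\mathcal A'$ under $(s_g)$ has dimension at least $\dim R'$. We use Wall realization, as in [CW].

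Write $U=U^C\oplus U'$, and let $\Sigma'\subset U'$ be the set of points with nontrivial isotropy in $C$. Let $Y$ be the quotient by $C$ of the compact exterior of $\Sigma'$ in the unit sphere $S(U')$. Then $\pi_1Y=C$.

Take $x\in L^s_{2m+\dim U'}(\mathbb ZC)$ restricting to zero on every proper subgroup. The multisignatures $\chi_x$ of such elements span $R'$.

Let $x$ act on the identity structure of $D^{2m}\times Y$ rel boundary. By the ordinary $s$-cobordism theorem, the result is represented by a homeomorphism of $D^j\times Y$ rel boundary, with a homotopy to the identity. Lift it and extend by the identity to get a $C$-homeomorphism $h_0$ of $D^j\times S(U')$.

Extend $h_0$ radially outside the unit disc. On $D^j\times D(U')$, take the identity on $\partial D^j\times D(U')$ and cone from the centre. This gives a block homeomorphism $h_x$ of $(U',\Sigma')$.

For a proper subgroup $C'$, the lift of the structure to the corresponding cover of $Y$ is trivial. So $h_0$ is $C'$-concordant to the identity. Extend the concordance radially and by coning. This shows that $h_x$ is $C'$-concordant to the identity rel $\Sigma'$.

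We next compute $s_g(h_x)$ for a generator $g$ of $C$. Let $M_0$ be the mapping torus of $h_x$ on $S^j\times D(U')$. The homotopy of $h_0$ gives a map $(M_0,\partial M_0)\to(D(U'),S(U'))$. The cycle $M_{h_x}$ is obtained from it by attaching an open collar.

Wall's normal cobordism gives a $C$-bordism $B$ over $S(U')$ from $S^1\times S^j\times S(U')$ to $\partial M_0$. Its equivariant signature is $\chi_x$. Form the closed manifold
$$Q=M_0\cup B\cup\big(S^1\times S^j\times D(U')\big).$$
Then $M_{h_x}$ is bordant to the disjoint union of $Q$ and the product cycle $S^1\times S^j\times U'$. The two outer pieces of $Q$ have no middle-dimensional homology. Lemma 2.2(d) and Novikov additivity give
$$s_g(h_x)=\operatorname{sign}(g,Q)=\pm\chi_x(g),$$
with a sign independent of $x$.

Since $\dim U^C\ge j+1$, the family $\operatorname{sc}(h_x)$ stabilizes to a family in $\mathcal L_C(U,\Sigma_C)$. It therefore defines an element of $\mathcal A_C$. By Lemma 4.2(b), this element lies in $\mathcal A'$. By Lemma 4.2(c), its invariants at the generators $g$ are $\pm\chi_x(g)$. As $x$ varies, these span a space of dimension $\dim R'$. ∎

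### 4.4. Proof of Theorem 4.1

By Lemma 4.2(a) and (b), a class in $\pi_j\mathcal L_W(U,\Sigma)$ that has finite order in $\mathcal B_j$ has finite order in $\ell_j(H)$. With Proposition 4.3, this settles the case of even $j$. Let $j=2m-1$.

**Injectivity.** Suppose $\sigma_w(\alpha)=0$ for every $w$ of odd order. Stabilize from $V_a$ to $V_{a+1}=V_a\oplus V_1$. An element $w\in W$ of even order has the eigenvalue $-1$ on $\mathbb R[G]^H$. So $V_1^H$ has a summand $\mathbb C_{-1}$ for $w$, and Lemma 2.2(b) gives $s_w(\alpha\times\mathrm{id})=0$.

All the invariants $s_w$ now vanish. By Proposition 4.4, the stabilized class has finite order in $\mathcal B_j$. Hence it has finite order in $\ell_j(H)$.

**Surjectivity.** Consider $(\sigma_w):\mathcal A\to\mathrm{Br}_m(W)$. By Proposition 4.4, its kernel restricts to zero on every cyclic subgroup of odd order. By Proposition 4.3, this kernel has dimension at most
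$$\dim R_m(W)-\dim\mathrm{Br}_m(W)=\dim\mathcal A-\dim\mathrm{Br}_m(W).$$
So the map is onto. By Lemma 4.2(c), every value attained by a block homeomorphism is attained by an element of $\ell_j(H)$. ∎

For $H=G$, put $\Sigma=\{0\}$, so that $\ell_j(G)=\pi_jTOP$. Theorem 4.1 then holds by the rational equivalence $BO\to BTOP$ [KS] and formula (1).

## 5. Proof of Theorem A

Let $\mathcal F$ be a set of subgroups closed under conjugation and passage to larger subgroups. For $V=V_a$, let $T^{\mathcal F}(V)\subset TOP_G(V)$ consist of the homeomorphisms that are the identity on $V^K$ for all $K\in\mathcal F$.

Let $H$ be maximal among the subgroups not in $\mathcal F$. Let $\mathcal F'$ be obtained by adding the conjugates of $H$ to $\mathcal F$. In the notation of §4, restriction to $U=V^H$ gives a sequence
$$T^{\mathcal F'}(V)\to T^{\mathcal F}(V)\to\mathcal L_W(U,\Sigma).\tag{5}$$

**Lemma 5.1.** *The restriction map in (5) has the homotopy lifting property for discs.*

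*Proof.* Since these are groups, it suffices to extend isotopies $\beta_t$ with $\beta_0=\mathrm{id}$, continuously in parameters.

For $x\in U$, let $d(x)=\operatorname{dist}(x,\Sigma)$. If $K\not\le H$, then $U\cap V^K\subset\Sigma$. So there is $\kappa>0$ such that $\operatorname{dist}(x,V^K)\ge\kappa\, d(x)$ for all such $K$ and all $x\in U$. For $0<\varepsilon<\kappa/2$, consider the tube
$$\{x+\varepsilon d(x)\nu:\ x\in U\setminus\Sigma,\ \nu\in U^\perp,\ |\nu|\le1\}.$$
It is $N_GH$-invariant and is disjoint from its other translates. It misses $V^K$ for every $K\in\mathcal F$. On this tube define
$$x+\varepsilon d(x)\nu\longmapsto x'+\varepsilon d(x')\nu,\qquad x'=\beta_{t(1-|\nu|)}(x).$$
Extend equivariantly to the translates, and by the identity elsewhere. This map and its inverse are continuous at $\Sigma$, because $\beta_t$ fixes $\Sigma$ and $d$ vanishes there. ∎

Put $t_j(\mathcal F)=\operatorname{colim}_a\pi_jT^{\mathcal F}(V_a)$. We claim that $t_j(\mathcal F)$ is torsion for even $j$, and that
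$$\sigma:t_{2m-1}(\mathcal F)\otimes\mathbb Q\to\bigoplus_{(K),\ K\notin\mathcal F}\mathrm{Br}_m(WK)$$
is an isomorphism.

The claim is trivial when $\mathcal F$ contains all subgroups. Assume it for $\mathcal F'$, and take the colimit of the long exact sequences of (5). By Theorem 4.1, the groups $t_j(\mathcal F)$ are torsion for even $j$, and
$$0\to t_{2m-1}(\mathcal F')\otimes\mathbb Q\to t_{2m-1}(\mathcal F)\otimes\mathbb Q\to\ell_{2m-1}(H)\otimes\mathbb Q\to0$$
is exact. The $H$-component of $\sigma$ factors through the last term and is an isomorphism on it. So the claim holds for $\mathcal F$.

The case $\mathcal F=\emptyset$ is Theorem A. ∎

## 6. Vector bundles

The following lemma extends Ewing's computation [E] for primes.

**Lemma 6.1.** *Let $d$ be odd, and let $\theta$ be a character of $(\mathbb Z/d)^\times$ with $\theta(-1)=(-1)^m$. Then*
$$\sum_{b\in(\mathbb Z/d)^\times}\bar\theta(b)\,c_m(\zeta_d^b)$$
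*vanishes if and only if $m=1$ and $\theta(2)=1$.*

*Proof.* If $d=1$, then $m$ is even and $c_m(1)\neq0$. Let $d>1$. For $\lambda=e^{2\pi i\alpha}\neq1$, put
$$e_m(\lambda)=\frac{d^m}{dx^m}\Big|_0\log\sinh(x+\pi i\alpha)=\frac{(-1)^{m-1}(m-1)!}{(\pi i)^m}\sum_{k\in\mathbb Z}(k+\alpha)^{-m},$$
where the sum is taken symmetrically if $m=1$. The identity $\coth u=\sinh(2u)/(2\sinh^2u)$ gives
$$c_m(\lambda)=2^me_m(\lambda^2)-2e_m(\lambda).$$
Hence the sum in the lemma equals
$$\big(2^m\theta(2)-2\big)\cdot\frac{2(-1)^{m-1}(m-1)!\,d^m}{(\pi i)^m}\,L(m,\bar\theta).$$
Here $L$ is the Dirichlet series of the possibly imprimitive character $\bar\theta$ modulo $d$. For $m\ge2$ it is nonzero by the Euler product. For $m=1$ it is nonzero by Dirichlet's theorem, since $\theta$ is odd. ∎

*Proof of Theorem B.* By Theorem A, we must find the kernel of the map (1). Complexification identifies its source and target with spaces of complex class functions. The map commutes with the action of $\Gamma$ by power maps. So we may treat the eigenspaces of $\Gamma$ separately.

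Let $\chi(g^b)=\theta(b)\chi(g)$ for all $g$ and $b$, where $\theta$ is a character of $\Gamma$ with $\theta(-1)=(-1)^m$. Then
$$n_{\lambda^b}(w,\chi^H)=\bar\theta(b)\,n_\lambda(w,\chi^H).$$
Thus the eigenvalues of order $d$ have multiplicity zero unless $\theta$ factors through $(\mathbb Z/d)^\times$. When it does, they contribute to (1) the number $\frac12 n_{\zeta_d}$ times the sum in Lemma 6.1. Only odd $d$ occur. So the eigenspace maps to zero if $\theta|_I\ne1$. It also maps to zero if $\theta|_I=1$, $m=1$ and $\theta(2)=1$.

We show that the map is injective on every other eigenspace. Suppose $\sigma(\chi)=0$. Take $g\in G$ and an odd divisor $d$ of its order, and put $H=\langle g^d\rangle$ and $w=gH$. For $\lambda^d=1$, the number $n_\lambda(w,\chi^H)$ is the multiplicity $n_\lambda(g,\chi)$ of $\lambda$ for $g$ on $\chi$. Lemma 6.1 and induction on $d$ give $n_\lambda(g,\chi)=0$ for every $\lambda$ of odd order.

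Let $P$ be the Sylow 2-subgroup of $\langle g\rangle$, and let $v$ be the odd part of $g$. Fourier inversion gives
$$\sum_{u\in P}\chi(uv)=0.$$
We now prove $\chi(g)=0$ by induction on the order of $g$. The terms in which $u$ does not generate $P$ vanish by induction. Each remaining term is $\chi(g^b)$ for some $b\in I$, and so equals $\chi(g)$. Hence $\chi=0$.

The sum of the eigenspaces that map to zero is the complexification of the stated $K_m$. The assertions about $TOP_G/O_G$ follow from the long exact homotopy sequence, since both classifying spaces have torsion homotopy in odd degrees. ∎

*Proof of Corollary C.* (1) In a 2-group, the only element of odd order in $WH$ is the identity. The invariant $\sigma(H,1)$ is the non-equivariant invariant of the $H$-fixed bundle. Apply Theorem A to $G$ and to the trivial group.

(2) By Theorem B, $K_m=0$ for all $m\ge2$ exactly when $I$ acts trivially on $R(G)\otimes\mathbb Q$.

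(3) Compare the $\Gamma$-invariants in degree 4. In the source, their dimension is the number of conjugacy classes of cyclic subgroups of $G$. In the target, it is the sum over $(H)$ of the number of conjugacy classes of odd order cyclic subgroups of $WH$. Equality forces $G$ to be a cyclic 2-group. Then (2) forces $|G|\le2$. Conversely, for $|G|\le2$ the map is injective and the dimensions agree.

(4) Choose $V$ with $\dim V^G>2m$, and choose $\alpha\in\pi_{2m-1}O_G(V)$ with $\chi_\alpha\ne0$ that is trivial in $\pi_{2m-1}TOP_G(V)$. Let $E_k$ be the bundle with clutching class $k\alpha$, and put $M_k=S(E_k\oplus\mathbb R)$. Each $M_k$ is $G$-homeomorphic to $S^{2m}\times S^V$, and $H_{2m}(M_k^G)=\mathbb Z$. On a generator, the equivariant Chern character of $TM_k\otimes\mathbb C$ takes the value $\pm k\chi_\alpha$. So the manifolds $M_k$, $k\ge0$, are pairwise not $G$-diffeomorphic. ∎
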